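\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{prob}{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{On groups elementarily equivalent to a polycyclic-by-finite group}
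\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all groups, finitely generated or not, that are elementarily equivalent to a given polycyclic-by-finite group $G$. To $G$ we attach a commutative ring $A$ of finite rank over $\Z$. The models of the theory of $G$ are exactly the abelian deformations of $G$ over those flat $A$-algebras which, modulo the nilradical of $A$, have models of true arithmetic as their components. This solves a problem of Miasnikov and Sohrabi that was open already for finitely generated nilpotent groups.
\end{abstract}

\section{Motivation}

To understand the first-order theory of an algebraic structure one would like to have a list of its models. Questions of this kind go back to Tarski, and for abelian groups they are answered by Szmielew's invariants \cite{Sz}. In their paper on groups of triangular matrices, Miasnikov and Sohrabi \cite{MS16} posed three such questions about non-abelian groups. The third is our subject.

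\begin{prob}
Let $G$ be a polycyclic-by-finite group. Describe all groups $H$ with $H\equiv G$.
\end{prob}

Finitely generated models are well understood. Oger \cite{Og} found a criterion for elementary equivalence of finitely generated finite-by-nilpotent groups, and Lasserre and Oger \cite{LO} found one for polycyclic-by-finite groups. A cohomological criterion in the nilpotent case is given in \cite{MS13}, where the description of arbitrary models, and of axioms for the theory, is left open.

Arbitrary models have been determined for particular families: by Belegradek \cite{Be} for $UT_n(\Z)$, and by Miasnikov and Sohrabi for free nilpotent groups \cite{MS11} and for triangular groups over rings of integers \cite{MS16,MS20}. In these cases one replaces $\Z$ by a ring $R\equiv\Z$ and then deforms a central extension by symmetric 2-cocycles. Recently Sohrabi \cite{So} studied rings with finitely generated additive group, as a route to nilpotent groups. He gives a description of the same kind when the largest ring of scalars is bi-interpretable with $\Z$.

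We solve the problem with no restriction on $G$, and obtain axioms for the theory of $G$ along the way. Two things happen in general that do not happen in the families above. First, different parts of $G$ may be completed over different models of arithmetic. Second, the ring of scalars may have nilpotent elements, and then the ring itself can be deformed. Already in nilpotency class 2 this gives models that cannot be obtained from any $R\equiv\Z$ by symmetric cocycles.

Several ideas are borrowed. Our ring of scalars is modelled on Myasnikov's largest ring of a bilinear map \cite{My}. Arithmetic was interpreted in polycyclic groups by Romanovskii \cite{Rsk}; see also \cite{La}. The congruence $(s^m-1)/(s-1)\equiv m \pmod{s-1}$ is a familiar device, used for instance by Khelif \cite{Kh}. Killing cocycles in a saturated extension is the method of \cite{Be,MS16}. Comparing two groups through a map that is invertible modulo a fixed integer follows \cite{Og,LO}. The role of derivations of nonstandard integers for rings with nilpotents was found in \cite{AKNS}. To these we add two tools from elsewhere. The $p$-adic analytic subgroup theorem lets us locate the definable scalars. A theorem of Gabber and Ramero on valuation rings lets us prove that flat deformations of arithmetic are invisible to first-order logic.

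Section~\ref{prelim:sec} fixes notation, states the results, and ends with a plan of the proofs.

\section{Preliminaries and statements of the main results}\label{prelim:sec}

\subsection{Preliminaries}

\subsubsection{Group-theoretic notation and facts}
We write $[x,y]=xyx^{-1}y^{-1}$, and $H'$ and $Z(H)$ for the derived subgroup and the center of $H$. For an abelian group $X$ put $X_\Q=X\otimes\Q$. A \emph{lattice} in a finite-dimensional $\Q$-space is a finitely generated subgroup that spans it.

The following facts can be found in \cite[Chapters 1, 3, 5, 6]{Se}. A polycyclic-by-finite group is finitely presented and virtually torsion-free, has the maximal condition on subgroups, and embeds in some $GL_d(\Z)$. If $\Gamma$ is polycyclic and $\Gamma'$ is nilpotent, then $C\Gamma'$ has finite index in $\Gamma$ for some nilpotent subgroup $C$. Finally, let $N$ be finitely generated, torsion-free and nilpotent, with rational Mal'cev Lie algebra $\fl$. Call a lattice $L\subset\fl$ \emph{small} if every homogeneous term of the Campbell--Hausdorff series maps $L\times L$ into $L$, and $\exp L$ is a subgroup of finite index in $N$. Then every lattice in $\fl$ has an integer multiple that is small.

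\subsubsection{Extensions and cocycles}
If $F$ is a finite group, every $\Q F$-module is flat and injective over $\Z F$. Over any ring $R$, an $(|R|+\aleph_0)^+$-saturated module $Z$ is pure-injective \cite[Chapter 2]{Pr}. For such $Z$,
\begin{equation}\label{ext:eq}
\Ext^1_R(W,Z)=0\quad\text{for every flat $R$-module } W.
\end{equation}
A \emph{1-cocycle} from a group to a module over it is a map $c$ with $c(xy)=c(x)+x\cdot c(y)$. Let $\phi:X\to H$ be a homomorphism and $c$ a 1-cocycle from $X$ to an abelian normal subgroup of $H$. Then $x\mapsto c(x)\phi(x)$ is again a homomorphism, the \emph{twist of $\phi$ by $c$}.

\subsubsection{Model-theoretic notation and facts}
We follow \cite{Ho}. The word \emph{definable} allows parameters, and quotients by definable equivalence relations. We write $X\preceq X^*$ for an elementary extension. If $X$ is a finitely generated abelian group, then $X^*/X$ is a $\Q$-vector space.

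Verbal subgroups of polycyclic-by-finite groups have finite width \cite[Chapter 2]{Words}. So in such a group the derived subgroup and all subgroups of finite index are definable. Maximal nilpotent subgroups are definable too \cite[Section 5]{MS16}. By J.~Robinson \cite{Rob}, $\Z$ is definable in every number field, and hence in every order of one.

A finitely generated group $\Gamma\le GL_d(\Z)$ is recursively enumerable, hence definable in the ring $\Z$. For $R\equiv\Z$ the same formula defines a group $\Gamma(R)\le GL_d(R)$, and $\Gamma\preceq\Gamma(R)$.

\subsection{Statements of the main results}\label{results:sec}

Fix a polycyclic-by-finite group $G\le GL_d(\Z)$. Let $\bG$ be the identity component of its Zariski closure and $\fg\subset M_d(\Q)$ the Lie algebra of $\bG$. Put $G^\circ=G\cap\bG$ and $\fd=[\fg,\fg]$. The group $\bG$ is solvable, and its derived group is unipotent with Lie algebra $\fd$. For $x\in\fg$ and $g\in\bG$ the operators $\ad x$ and $\Ad g-1$ take values in $\fd$, so they can be followed by endomorphisms of $\fd$.

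\medskip\noindent\textbf{The ring of scalars.}
Let $\fn\subset\ad\fg$ be the span of the logarithms of the unipotent elements of $\Ad G^\circ$. Put
\begin{align*}
P&=\{a\in\End_\Q(\fd): a \text{ commutes with }\Ad G,\ a\ad\fg\subset\ad\fg\},\\
J_\Q&=\{a\in P: a\text{ is nilpotent},\ a\ad\fg\subset\fn\}.
\end{align*}
The algebra $P$ is commutative. For an idempotent $e\in P$ put $g_e=1+e(\Ad g-1)$. Call $e$ \emph{splitting} if $g_e\in\Ad G^\circ$ for all $g$ in some subgroup of finite index in $G^\circ$. The splitting idempotents form a finite Boolean algebra; let $e_1,\dots,e_k$ be its atoms.

In Lemma~\ref{choice:lem} we choose a torsion-free subgroup $\Gamma\le G^\circ$, normal and of finite index in $G$, and a lattice $J\subset J_\Q$ closed under products and under multiplication by the $e_i$. Any choice satisfying that lemma will do. Put $F=G/\Gamma$. The \emph{ring of scalars} is
\[A=\Z e_1\oplus\dots\oplus\Z e_k\oplus J.\]
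A commutative $A$-algebra $S$ is \emph{arithmetical} if it is flat over $A$ and each ring $R_i=e_iS/e_iJS$ is elementarily equivalent to $\Z$. If $J=0$, this just means that $S=R_1\times\dots\times R_k$ with $R_i\equiv\Z$.

\medskip\noindent\textbf{Completions.}
Let $S$ be arithmetical. Let $\Gamma[S]$ be the group of all matrices in $GL_d(S)\cap\bG(S_\Q)$ whose image in $GL_d(R_i)$ lies in $\Gamma(R_i)$ for every $i$. It is normalized by $G$. Let $\fk_S$ be the kernel of $\fd\otimes_\Z S\to\fd\otimes_AS$. Since $A$ commutes with $\Ad G$ and $\Ad\bG$, this is an ideal of $\fg\otimes S$ invariant under $G\,\Gamma[S]$. The \emph{completion of $G$ over $S$} is
\[G^S=G\,\Gamma[S]\,/\,(\Gamma[S]\cap\exp\fk_S),\]
and $\Gamma^S$ denotes the image of $\Gamma[S]$ in it. If $A=\Z$, then $G^R=G(R)$. If $G$ is virtually abelian, then $A=S=0$, and we put $G^S=G$ and $\Gamma^S=\Gamma$ instead.

\medskip\noindent\textbf{Abelian deformations.}
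A \emph{$G$-pair} is a group $H$ with a normal subgroup $H_0$ and a homomorphism $\iota:G\to H$ that induces an isomorphism $G/\Gamma\to H/H_0$. Examples are $(G,\Gamma)$ and $(G^S,\Gamma^S)$. A $G$-pair gives four $\Z F$-modules:
\[Z_H=Z(H_0),\quad I_H=Z_H\cap H_0',\quad M_H=Z_H/I_H,\quad W_H=H_0/\iota(\Gamma)H_0'.\]
The projection $H_0\to W_H$ extends to a 1-cocycle $w:H\to W_H$ by the rule $w(x\iota(g))=w(x)$.

The \emph{core} $\CC(H)$ consists of the two groups $H/Z_H$ and $H_0'$, the subgroup $H_0/Z_H$, the commutator map $(H_0/Z_H)^2\to H_0'$, and constants for the cosets $\iota(g)Z_H$. Following P.~Hall \cite{Ha}, we call an isomorphism of cores an \emph{isoclinism}. By looking at commutators one sees that an isoclinism respects the action of $H$ on $H_0'$, the module $I_H$, and the restriction of $\iota$ to $\Gamma'$.

Let $t_1$ and $t_2$ be the orders of the torsion subgroups of $M_G$ and $\Gamma/Z_G\Gamma'$, and put $n=|F|t_1t_2$. A $G$-pair $H$ is an \emph{abelian deformation of $G$ over $S$} if:
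\begin{enumerate}
\item[(D1)] $H$ is isoclinic to $G^S$;
\item[(D2)] $M_H$ has finite torsion subgroup, has the same annihilator in $\Z F$ as $M_G$, and $M_H/mM_H\cong M_G/mM_G$ as $\Z F$-modules for all $m\ge1$;
\item[(D3)] $M_H=\iota(M_G)+nM_H$.
\end{enumerate}
In (D3), note that $Z_G$ is central in $\bG$, so $\iota(Z_G)\le Z_H$ by (D1). A group is called an abelian deformation if it can be made into such a $G$-pair.

\begin{thm}\label{nec:thm}
Let $G$ be polycyclic-by-finite. Every group elementarily equivalent to $G$ is an abelian deformation of $G$ over some arithmetical $A$-algebra.
\end{thm}

No further condition is needed for the converse, so we obtain the solution of the problem.

\begin{thm}\label{main:thm}
Let $G$ be polycyclic-by-finite and let $H$ be any group. Then $H\equiv G$ if and only if $H$ is an abelian deformation of $G$ over some arithmetical $A$-algebra $S$.
\end{thm}

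\begin{corollary}\label{axioms:cor}
There is a formula $\phi(\bar x)$, and there are interpretations with parameters $\bar x$ of rings $R_1,\dots,R_k$ and of a $\Z F$-module $M$, such that the following statements axiomatize $Th(G)$: some $\bar x$ satisfies $\phi$, and for every such $\bar x$ we have $R_i\equiv\Z$ and $M\equiv M_G$.
\end{corollary}

Every $S$ occurs, and the deformations over it can be written down. Let $U$ be a $G$-pair with $Z_U=\iota(Z_G)I_U$. Take an exact sequence of $\Z F$-modules $0\to Z\to E\xrightarrow{\nu}W_U\to0$ and a homomorphism $j:Z_U\to Z$ that is injective on $I_U$. Letting $U$ act on $E$ through $F$, put
\[U(j,E)=\{(x,u)\in E\rtimes U:\nu(x)=w(u)\}\,/\,\{(-j(z),z):z\in Z_U\}.\]
When $F=1$, this replaces the center of $U$ by $Z$ and changes the multiplication by a symmetric 2-cocycle of $E$.

\begin{thm}\label{construct:thm}
For every arithmetical $S$ there is an abelian deformation $U$ over $S$ with $\iota:M_G\to M_U$ bijective. The abelian deformations over $S$ are, up to isomorphism, the groups $U(j,E)$ for which the module $Z/j(I_U)$, with the induced map from $M_G$, satisfies \textup{(D2)} and \textup{(D3)}.
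\end{thm}

The sufficiency in Theorem~\ref{main:thm} rests on a result about rings.

\begin{thm}\label{ring:thm}
A commutative $A$-algebra is an elementary extension of $A$ if and only if it is arithmetical.
\end{thm}

Sometimes no deformation is needed. This is so, for instance, when $A=\Z$ and $\Gamma$ has trivial center.

\begin{thm}\label{rigid:thm}
Suppose that $A=\Z$ and $\Hom_{\Z F}(\Gamma/\Gamma',Z(\Gamma))=0$. Then $H\equiv G$ if and only if $H\cong G(R)$ for some $R\equiv\Z$.
\end{thm}

That symmetric cocycles are needed in general is known from \cite{Be}. Our last theorem shows that deformations of the ring are needed as well.

\begin{thm}\label{example:thm}
Let $G=UT_3(\Z[\varepsilon])$, where $\varepsilon^2=0$. There is a countable group $H\equiv G$ that is not isoclinic, in Hall's sense, to $G(R)$ for any $R\equiv\Z$.
\end{thm}

Section~\ref{scalars:sec} justifies the definitions of $A$ and $G^S$. Theorem~\ref{ring:thm} is proved in Section~\ref{ring:sec} and Theorem~\ref{construct:thm} in Section~\ref{abdef:sec}. In Section~\ref{def:sec} we show that $A$ is definable in $G$. Section~\ref{nec:sec} contains the proof of Theorem~\ref{nec:thm}, and Section~\ref{suff:sec} those of Theorem~\ref{main:thm} and Corollary~\ref{axioms:cor}. The last two sections prove Theorems~\ref{rigid:thm} and~\ref{example:thm}.

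\section{The ring of scalars and the completions $G^S$}\label{scalars:sec}

There is nothing to prove in this section if $\fd=0$, so assume $\fd\neq0$. Every subgroup of finite index in $G^\circ$ is Zariski dense in $\bG$. In particular, an endomorphism of $\fd$ that commutes with $\Ad G$ also commutes with $\Ad\bG$ and $\ad\fg$.

\begin{lemma}\label{P:lem}
The algebra $P$ is commutative and $J_\Q$ is an ideal of it. For an idempotent $e\in P$, the map $g\mapsto g_e$ is a homomorphism $\bG\to GL(\fg)$ with differential $x\mapsto e\ad x$. The splitting idempotents form a Boolean algebra.
\end{lemma}
\begin{proof}
Let $a,b\in P$ and $x,y\in\fg$. Write $a\ad x=\ad x'$ and $b\ad y=\ad y'$. Then
\[ba[x,y]=b[x',y]=[x',y']=a[x,y']=ab[x,y].\]
So $P$ is commutative, and it follows that $J_\Q$ is an ideal. Since $e$ commutes with $\Ad g$ on $\fd$, multiplying out gives $g_eh_e=(gh)_e$, and $g_eg_f=g_{e+f}$ when $ef=0$. Thus $g_{1-e}=g_e^{-1}\Ad g$. Also, if $g_e=\Ad h$, then $g_{ef}=h_f$. Hence the splitting idempotents are closed under complements and products.
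\end{proof}

\begin{lemma}\label{choice:lem}
One can choose $\Gamma$ and $J$ so that $G$ embeds in $G^A$ and $\Gamma^A=\Gamma\cdot Z(\Gamma^A)$. In particular $\CC(G^A)=\CC(G)$.
\end{lemma}
\begin{proof}
Let $\Gamma_1\le G^\circ$ be torsion-free, and normal of finite index in $G$. Put
\[\Gamma=\{g\in\Gamma_1: g_{e_i}\in\Ad\Gamma_1\text{ for all }i\}.\]
This subgroup has finite index, and it is normal because the $e_i$ commute with $\Ad G$. If $g\in\Gamma$ and $g_{e_i}=\Ad h$ with $h\in\Gamma_1$, then each $h_{e_j}$ is $\Ad h$ or $1$. So $h\in\Gamma$, that is, $g_{e_i}\in\Ad\Gamma$. Let $J_0\subset J_\Q$ be a lattice closed under products and under the $e_i$. We take $J=mJ_0$, with $m$ to be specified.

Regard $\bG(A_\Q)$ as the group of rational points of a connected $\Q$-group with Lie algebra $\fg\otimes A$. Then $\Gamma^A$ lies in the quotient of this group by $\exp\fk_A$, whose Lie algebra is $\tilde\fg=(\fg\otimes A)/\fk_A$. As $\fk_A$ is the kernel of the multiplication $\fd\otimes A\to\fd$, the algebra $\fg=\fg\otimes1$ embeds in $\tilde\fg$, and $G$ embeds in $G^A$. In $\tilde\fg$ we have
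\[[x\otimes a,y\otimes b]=ab[x,y]\in\fd.\]
If $a\ad x=\ad x'$, then $x\otimes a-x'$ is therefore central. So $\tilde\fg$ is the sum of $\fg$ and its center, and an element of $\Gamma^A$ that acts trivially on $\fg$ is central. It remains to show that every element of $\Gamma[A]$ acts on $\fg\subset\tilde\fg$ as an element of $\Ad\Gamma$.

The group $\Gamma[A]$ is generated by the matrices $e_ig+(1-e_i)$ with $g\in\Gamma$, and by its elements congruent to $1$ modulo $J$. A matrix of the first kind acts as $g_{e_i}\in\Ad\Gamma$. A matrix of the second kind is $\exp y$, where
\[y=\sum x_s\otimes a_s\in(\fg\otimes J_\Q)\cap\tfrac mqM_d(J_0)\]
and $q$ depends only on the nilpotency index of $J_\Q$. It acts as $\exp(\sum a_s\ad x_s)$. The exponent lies in $m$ times a fixed lattice of $\fn$. Now $\fn$ is the Mal'cev Lie algebra of the group of unipotent elements of $\Ad\Gamma$. So a suitable $m$ puts all these operators in $\Ad\Gamma$.
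\end{proof}

We fix such $\Gamma$ and $J$ from now on. The identification $(\Gamma^A)'=\Gamma'$ is given by
\begin{equation}\label{beta:eq}
\exp\Big(\sum v_s\otimes a_s\Big)\longmapsto\exp\Big(\sum a_sv_s\Big)\qquad(v_s\in\fd,\ a_s\in A).
\end{equation}

\begin{lemma}\label{interp:lem}
One system of formulas, with constants from $A$, interprets the $G$-pair $G^S$ in $S$ for all arithmetical $S$.
\end{lemma}
\begin{proof}
The ring $S$ is flat over $A$, hence torsion-free. So $GL_d(S)\cap\bG(S_\Q)$ is defined by polynomial equations over $\Z$. The ideal $JS$ is finitely generated, so $\Gamma[S]$ is definable. The group $G\,\Gamma[S]$ is a union of $|F|$ cosets of it, represented by integer matrices.

Put $K=M_d(A)\cap\fk_A$, a finitely generated $A$-module. The module $M_d(A)/K$ is torsion-free over $\Z$, and by flatness so is $M_d(S)/SK$. Hence $M_d(S)\cap\fk_S=SK$, which is definable. Finally, $x\in GL_d(S)$ lies in $\exp\fk_S$ if and only if $(x-1)^d=0$ and $d!\log x\in SK$.
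\end{proof}

\section{Elementary extensions of the ring $A$}\label{ring:sec}

Write $\mathbb{L}_{R'/R}$ for the cotangent complex of a ring map $R\to R'$. Call the map \emph{differentially flat} if $\mathbb L_{R'/R}$ is a flat $R'$-module placed in degree $0$. We use the following properties from \cite[Chapters II and III]{Il}. The complex $\mathbb L$ commutes with localization and flat base change. The $R$-algebra extensions of $R'$ by a square-zero ideal $\fa$ are classified by $\Ext^1_{R'}(\mathbb L_{R'/R},\fa)$.

\begin{thm}[{\cite[Theorems 6.5.8 and 6.5.20]{GR}}]\label{GR:thm}
Let $V\subset V'$ be the valuation rings of an extension of valued fields, the smaller field being algebraically closed. Then $H_i(\mathbb L_{V'/V})=0$ for $i>0$, and $\Omega_{V'/V}$ is a torsion-free, hence flat, $V'$-module.
\end{thm}

\begin{lemma}\label{flat:lem}
If $R\preceq R'$ are models of $Th(\Z)$, then $R\to R'$ is differentially flat.
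\end{lemma}
\begin{proof}
A domain is \emph{Pr\"ufer} if its localizations at primes are valuation rings. This is a first-order property: for all $a,b$ there is $t$ with $ta\in(b)$ and $(1-t)b\in(a)$. For each degree, the following is a sentence true in $\Z$: for every irreducible polynomial $f$ of that degree over the fraction field $K$, the field $K[x]/(f)$ has a basis whose integral span is a Pr\"ufer subring.

So every finite extension of the fraction field of $R$ is the fraction field of a Pr\"ufer domain $O$ that is free of finite rank over $R$. Pr\"ufer domains are integrally closed, so $O$ is the integral closure of $R$ in that extension. Since $R\preceq R'$, the ring $O\otimes_RR'$, which has the same structure constants, is also a Pr\"ufer domain.

Let $\bar R$ be the integral closure of $R$ in an algebraic closure of its fraction field. It is the directed union of the rings $O$. Hence $\bar R$ is faithfully flat over $R$, and $\bar R\subset\bar R\otimes_RR'$ is an inclusion of Pr\"ufer domains. Theorem~\ref{GR:thm}, applied at each prime of the larger ring, shows that this inclusion is differentially flat. Its cotangent complex is $\bar R\otimes_R\mathbb L_{R'/R}$, and the lemma follows by faithfully flat descent.
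\end{proof}

\begin{lemma}\label{lift:lem}
Let $T\to R$ be a surjection of commutative rings with square-zero kernel $\fa$, definable in some structure $\mathcal M$, and let $R\equiv\Z$. Then in some elementary extension of $\mathcal M$ the surjection has a section that is a ring homomorphism.
\end{lemma}
\begin{proof}
Take a chain $\mathcal M=\mathcal M_0\preceq\mathcal M_1\preceq\cdots$ with $\mathcal M_{j+1}$ being $|\mathcal M_j|^+$-saturated. Write $T_j,R_j,\fa_j$ for the objects defined in $\mathcal M_j$, and put $R_{-1}=\Z\preceq R_0$. We construct ring maps $\sigma_j:R_j\to T_{j+1}$ that lift the inclusions $R_j\subset R_{j+1}$, each extending the previous one. There is a unique $\sigma_{-1}$.

Given $\sigma_{j-1}$, the preimage of $R_j$ in $T_{j+1}$ is an $R_{j-1}$-algebra, and is an extension of $R_j$ by $\fa_{j+1}$. Its class lies in $\Ext^1_{R_j}(\mathbb L_{R_j/R_{j-1}},\fa_{j+1})$. This group vanishes by Lemma~\ref{flat:lem} and \eqref{ext:eq}. A splitting gives $\sigma_j$. The union of the $\sigma_j$ is a section in the union of the chain.
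\end{proof}

\emph{Proof of Theorem~\ref{ring:thm}.} Suppose that $S/JS$ is torsion-free. Since $J$ is nilpotent, the local criterion \cite[Theorem 22.3]{Ma} gives
\begin{equation}\label{flat:eq}
S\text{ is flat over }A\iff J\otimes_AS\to S\text{ is injective}.
\end{equation}
The module $J$ is finitely presented, so the right-hand side is one sentence with constants from $A$. Hence every elementary extension of $A$ is arithmetical.

Conversely, let $S$ be arithmetical. Finite products preserve elementary extensions, so we may treat each $e_iA\to e_iS$ separately and assume $k=1$. Put $R=S/JS$. Suppose that $S/J^mS\to R$ has a ring section, as it does for $m=1$. Add the section to the language, and let $T$ be the preimage of its image in $S/J^{m+1}S$. By Lemma~\ref{lift:lem}, after an elementary extension $S/J^{m+1}S\to R$ has a section too.

After finitely many steps we reach $S^*\succeq S$ with a section $R^*\to S^*$. The resulting $A$-algebra map $A\otimes R^*\to S^*$ is an isomorphism modulo $J$. It is therefore an isomorphism, because $J$ is nilpotent and $S^*$ is flat by \eqref{flat:eq}. The formulas that interpret $A$ in $\Z$ interpret $A\otimes R^*$ in $R^*$. So $A\preceq S^*$, and hence $A\preceq S$. \qed

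\begin{corollary}\label{core:cor}
If $S$ is arithmetical, then $\CC(G)\preceq\CC(G^S)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{ring:thm} and Lemma~\ref{interp:lem}, $G^A\preceq G^S$ as $G$-pairs. By Lemma~\ref{choice:lem} the core of $G^A$ is $\CC(G)$. It is definable because the commutator width is finite.
\end{proof}

\section{Abelian deformations of $G$}\label{abdef:sec}

Two isoclinic $G$-pairs differ by an extension of modules, in the following sense.

\begin{lemma}\label{diff:lem}
Let $U$ and $H$ be isoclinic $G$-pairs, with $\iota^{-1}(U_0')=\Gamma'$. Let $X\le U\times H$ consist of the $(u,h)$ such that $uZ_U$ corresponds to $hZ_H$, and make $X$ a $G$-pair diagonally. Then there is an exact sequence of $\Z F$-modules
\begin{equation}\label{diff:eq}
0\to Z_H\to W_X\to W_U\to0.
\end{equation}
If it splits, the isoclinism is induced by a homomorphism $U\to H$ that commutes with $\iota$. Such a homomorphism is bijective if it induces a bijection $M_U\to M_H$.
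\end{lemma}
\begin{proof}
The subgroup $X_0'$ is the graph of the given isomorphism $\beta:U_0'\to H_0'$. Since $\beta\iota=\iota$ on $\Gamma'=\iota^{-1}(U_0')$, the subgroup $\iota(\Gamma)X_0'$ meets $1\times Z_H$ trivially. It projects onto $\iota(\Gamma)U_0'$, and $1\times Z_H$ is the kernel of $X\to U$. This proves exactness.

Let $r:W_X\to Z_H$ be a retraction. The twist of the projection $X\to H$ by $-r\circ w$ kills $1\times Z_H$, so it factors through $U$. It commutes with $\iota$ because $w\iota=0$, and it induces the isoclinism. A homomorphism that induces an isoclinism is bijective on $U/Z_U$ and on $I_U$, which gives the last assertion.
\end{proof}

\emph{Proof of Theorem~\ref{construct:thm}.} By Corollary~\ref{core:cor}, $\CC(G^S)$ embeds elementarily in $\CC(G^*)$ for a sufficiently saturated $G^*\succeq G$. Let $Y\le G^*$ be the preimage of the image of $G^S/Z_{G^S}$. Then $Y$ is a $G$-pair containing $G$, it is isoclinic to $G^S$, and $Z_Y=Z_{G^*}$.

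Put $V=Z_Y/Z_GI_Y$. Both $Z_Y/Z_G$ and $I_Y/I_G$ are $\Q$-spaces, so $V$ is a $\Q F$-module. It embeds in $W_Y$. Indeed, if $z\in Z_Y$ equals $\gamma y$ with $\gamma\in\Gamma$ and $y\in Y_0'$, then $\gamma\in Z_G\Gamma'$ because $G\preceq G^*$, and so $z\in Z_GI_Y$. As $V$ is injective, there is a retraction $r:W_Y\to V$. Let
\[U=\{y\in Y: r(w(y))=0\}.\]
This is a subgroup containing $G$, with $Y=Z_YU$ and $U\cap Z_Y=Z_GI_Y$. Hence $U$ is isoclinic to $Y$ and $Z_U=Z_GI_U$. Moreover $G\cap U_0'=\Gamma'$, again because $G\preceq G^*$. So $M_U=M_G$.

Make $H=U(j,E)$ a $G$-pair by $\iota(g)=(0,g)$, with $H_0$ consisting of the classes of the $(x,u)$ with $u\in U_0$. The commutator of two such elements $(x,u)$ and $(x',u')$ is $(0,[u,u'])$. Since $j$ is injective on $I_U$, it follows that $H_0'\cong U_0'$ and $Z_H\cong Z$. So $H$ is isoclinic to $U$, and $M_H=Z/j(I_U)$.

Conversely, let $H$ be any $G$-pair isoclinic to $U$, and form $X$ as in Lemma~\ref{diff:lem}. Take $Z=Z_H$ and $E=W_X$. Let $j:Z_GI_U\to Z$ be $\iota$ on $Z_G$ and $\beta$ on $I_U$. By \eqref{diff:eq}, the map $(u,h)\mapsto(w(u,h),u)$ is an isomorphism of $X$ onto $\{(x,u)\in E\rtimes U:\nu(x)=w(u)\}$. For $z\in Z_U$ we have $w(z,j(z))=0$, so $(z,1)$ is sent to $(-j(z),z)$. Therefore $H\cong X/(Z_U\times1)\cong U(j,E)$. \qed

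\section{Definability of the ring of scalars}\label{def:sec}

In this section $\fd\ne0$, and definability refers to the group $G$. We first find a smallest definable ring $B$ of operators on $\fd$. We then show that $B_\Q\subset A_\Q$, from which the definability of $A$ follows easily.

\subsection{Definable rings of operators}

Let $N\le\Gamma$ be a definable nilpotent subgroup, with Mal'cev Lie algebra $\fl$. A small lattice of $\fl$ is identified by $\exp$ with a subgroup of finite index in $N$, hence with a definable set. For a suitable $q\geq 1$, the elements $\exp q(x+y)$ and $\exp q[x,y]$ are fixed group words in $\exp x$ and $\exp y$. Roots in $N$ are unique, so addition and the bracket are definable. Any other lattice is coded by a small multiple of it. Thus all lattices in $\fl$ are definable abelian groups, and inclusions, brackets, the logarithm on $N$, and conjugation by the normalizer of $N$ are definable.

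For $N=\Gamma'$ we have $\fl=\fd$, since $\Gamma'$ is dense in the derived group of $\bG$. Fix a small $G$-invariant lattice $L\subset\fd$.

\begin{lemma}\label{family:lem}
The maps $x\mapsto mx$ on $L$, for $m\in\N$, all belong to one definable family.
\end{lemma}
\begin{proof}
Call a subspace of $\fd$ \emph{scalable} if some lattice in it is definable and has the stated property. Then every lattice in it does. A sum of scalable subspaces is scalable. We exhibit two kinds.

Let $C$ be a maximal nilpotent subgroup of $\Gamma$, and let $v_1,\dots,v_t$ be a basis of a lattice $L_C$ in its Lie algebra $\fl$. Then $\sum_i[L_C,v_i]$ is a definable lattice in $[\fl,\fl]$. In it, $y=mx$ holds if and only if there are $x_i\in L_C$ with
\[x=\sum[x_i,v_i],\qquad y=\sum[x_i,mv_i].\]
This is one formula with parameters $v_i,mv_i$. Now $[\fl,\fl]$ is the Lie algebra of $C'\le\Gamma'$. So the span of $\log C'$ in $\fd$ is scalable.

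Next let $\gamma\in\Gamma$. Let $\fv_\gamma\subset\fd$ be the largest $\gamma$-invariant subspace on which no eigenvalue of $\gamma$ is a root of unity. The lattice $V=L\cap\fv_\gamma$ is the kernel of a polynomial in $\Ad\gamma$, so it is definable. The centralizer $T$ of $\gamma$ in $\Gamma$ acts on it. Let $\Sigma$ be the set of $s\in T$ such that $s-1$ is injective on $V$. It contains all positive powers of $\gamma$. Since $\gamma$ has finite order on each $V/qV$, we get $\bigcap_{s\in\Sigma}(s-1)V=0$. Let $(v_i)$ be a basis of $V$. We claim that, for $x,y\in V$, the equality $y=mx$ holds if and only if for every $s\in\Sigma$ there is $t\in T$ with
\[(t-1)v_i\equiv(s-1)mv_i\ \text{ for all } i,\qquad(t-1)x\equiv(s-1)y\pmod{(s-1)^2V}.\]
If $y=mx$, take $t=s^m$. Conversely, the congruences give $(s-1)(y-mx)\in(s-1)^2V$. So $y-mx\in(s-1)V$ for all $s\in\Sigma$, and $y=mx$. Thus $\fv_\gamma$ is scalable.

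The sum $\fw$ of all the $\fv_\gamma$ is $\Gamma$-invariant, hence an ideal of $\fg$. The eigenvalues of $\Gamma$ on $\fd/\fw$ are roots of unity of bounded degree. As $\bG$ is connected, they all equal $1$, and so $\bG/\exp\fw$ is nilpotent. Choose $C$ above so that $C\Gamma'$ has finite index in $\Gamma$. In a finitely generated nilpotent group, a subgroup of finite index modulo the derived subgroup has finite index. So $C$ is dense in $\bG/\exp\fw$, and $\log C'$ spans $\fd$ modulo $\fw$. Hence $\fd$ is scalable.
\end{proof}

Call a subset of $\End_\Z(L)$ definable if its members form a definable family. If $X$ is such a subset and contains $\N$, then the ring generated by $X$ is definable. Indeed, this ring has a finite $\Z$-basis $(\omega_s)$, each $\omega_s$ is a definable map, and the ring equals $\sum_s(X-X)\omega_s$. So by Lemma~\ref{family:lem} definable unital subrings of $\End_\Z(L)$ exist. Fix one, $B$, of least additive rank. Then
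\begin{equation}\label{min:eq}
\text{every definable $X$ with $\N\subset X\subset B$ generates the $\Q$-algebra $B_\Q$.}
\end{equation}

\begin{lemma}\label{B:lem}
The ring $B$ is commutative and commutes with $\Ad G$. If $\fp_1,\dots,\fp_l$ are its minimal primes, then $B/\fp_i=\Z$ for all $i$.
\end{lemma}
\begin{proof}
Apply \eqref{min:eq} to the center of $B$ and to the centralizer of $\Ad G$ in $B$. The ideal $\fp_i$ is finitely generated, hence definable, and $B/\fp_i$ is an order in a number field. By Robinson's theorem $\Z+\fp_i$ is definable, and \eqref{min:eq} shows that the number field is $\Q$.
\end{proof}

Let $\pi_i:B_\Q\to\Q$ be the homomorphism with $\pi_i(\fp_i)=0$, and let $f_i$ be the corresponding primitive idempotent of $B_\Q$.

\subsection{Comparison of $B$ with $A$}

For $\gamma\in GL_d(\Z)$ let $\fl_\gamma$ be the Lie algebra of the Zariski closure of $\langle\gamma\rangle$. The next statement is the $p$-adic analytic subgroup theorem, applied to that closure.

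\begin{thm}[{\cite[Theorem 1]{Mat}, \cite[Theorem 2.2]{FP}}]\label{trans:thm}
Let $p$ be an odd prime and let $\gamma\in GL_d(\Z)$ be congruent to $1$ modulo $p$. If $\fw\subset M_d(\Q)$ is a subspace and the $p$-adic logarithm of $\gamma$ lies in $\fw\otimes\Q_p$, then $\fl_\gamma\subset\fw$.
\end{thm}

\begin{proposition}\label{BA:prop}
$B_\Q\subset A_\Q$.
\end{proposition}
\begin{proof}
\emph{Step 1: a first-order property of the natural numbers.} Let $h_1,\dots,h_r$ generate $\Gamma$, and for $g\in\bG$ put $\partial(g)=(\log[g,h_j])_{j\le r}$. For $b\in B$ let
\[\Gamma_b=\{g\in\Gamma:(\Ad g-1)L\subset bL,\ \partial(g)\in bL^r\}.\]
The torsion-free quotient of $L/\fp_iL$ is a definable free module over $B/\fp_i=\Z$. Fix a basis of it, and let $\rho_i(g)$ be the matrix of $g\in\Gamma$. Let $X$ be the set of $a\in B$ with the following property: for all $b\in B$ and $g\in\Gamma_b$ there is $g'\in\Gamma$ such that
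\begin{equation}\label{X:eq}
\partial(g')\equiv a\,\partial(g)\pmod{b^2L^r},\qquad\rho_i(g')=\rho_i(g)^{\pi_i(a)}\quad(i=1,\dots,l).
\end{equation}
Exponentiation of integer matrices is recursive, hence definable in each ring $B/\fp_i$. So $X$ is definable.

For $a=m\in\N$ we can take $g'=g^m$. Indeed, $b$ commutes with $\Ad g$ and $\ad\fd$, and $L$ is small. So modulo $b^2L$ the element $g$ acts trivially on $bL$, and the Campbell--Hausdorff product on $bL$ is addition. The congruence now follows by induction from $[g^{m+1},h]=g[g^m,h]g^{-1}[g,h]$. By \eqref{min:eq}, $X$ generates $B_\Q$.

\emph{Step 2: eigenvalues.} Triangularize $\rho_i(\Gamma)$ over $\bar\Q$, and let $\chi_i(g)$ be the diagonal of $\rho_i(g)$. Put $\chi=(\chi_1,\dots,\chi_l)$ and $N=\ker\chi$. A product of powers of the $\fp_i$ is zero, so $\fd$ has a filtration whose factors are quotients of sums of modules $\fd/\fp_i\fd$. Hence $N$ consists of the $g\in\Gamma$ with $\Ad g$ unipotent, and $\log\Ad N$ spans $\fn$.

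The group $\Gamma/\exp L$ is finitely generated with finite derived subgroup, so its center has finite index. Thus $\Gamma_b$ for $b=1$ is a subgroup of finite index in $\Gamma$. Let $a\in B_\Q$ act on the $i$-th summand of $\bigoplus_i\chi_i(\Gamma)_\Q$ as $\pi_i(a)$. By \eqref{X:eq} with $b=1$, the subspace $\chi(\Gamma)_\Q$ is invariant under $X$. It is then invariant under all the $f_i$, so it is the whole sum. Consequently the normal subgroups
\[N_i=\{g\in\Gamma:\chi_j(g)=1\text{ for all }j\ne i\}\]
generate a subgroup of finite index in $\Gamma$.

Let $\fg_i$ be the Lie algebra of the Zariski closure of $N_i$. Then $\fg=\sum\fg_i$ and $\fn\subset\ad\fg_i$. Also $\fg_i=\sum_{\gamma\in N_i}\fl_\gamma$. Indeed, this sum is an ideal generated by algebraic subalgebras, so it is the Lie algebra of a closed normal subgroup, modulo which $N_i$ is periodic and therefore finite.

\emph{Step 3: a $p$-adic limit.} We claim that
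\begin{equation}\label{key:eq}
(a-\pi_i(a))\ad\fg_i\subset\fn\qquad\text{for all }a\in B_\Q.
\end{equation}
Since $\fn\subset\ad\fg_i$, the elements $a$ with this property form a subalgebra. So let $a\in X$, put $m=\pi_i(a)$, and let $\gamma\in N_i$. We must show that $(a-m)\ad\fl_\gamma\subset\fn$.

Fix an odd prime $p$. Replacing $\gamma$ by a power does not change $\fl_\gamma$. So we may assume that $\gamma$ is central modulo $\exp L$ and that $\gamma=\exp\xi$, with $\xi\in\fg\otimes\Q_p$ as small as we wish. The analytic functions $\Ad\exp(t\xi)-1$ and $\partial(\exp t\xi)$ vanish at $t=0$. Hence we may also assume that $\gamma^{p^s}\in\Gamma_{p^s}$ for all $s$. Let $g_s$ be the element $g'$ given by \eqref{X:eq} for $b=p^s$ and $g=\gamma^{p^s}$. As $s\to\infty$,
\[p^{-s}\partial(g_s)\longrightarrow\big(a(1-\Ad h_j)\xi\big)_j.\]

Up to an isomorphism of varieties, $\partial$ is the orbit map of $(h_1,\dots,h_r)$ under conjugation. The stabilizer of this tuple is the center of $\bG$. So $\partial$ induces an isomorphism of $\Ad\bG$ onto a locally closed subvariety of $\fd^r$. Its differential at $1$ sends $\ad x$ to $((1-\Ad h_j)x)_j$. It follows that $\Ad g_s\to1$ and that $p^{-s}\log\Ad g_s$ converges to some $\ad\eta$, where $\eta\in\fg\otimes\Q_p$ satisfies
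\[(1-\Ad h)\eta=a(1-\Ad h)\xi\]
for $h=h_1,\dots,h_r$. Both sides are 1-cocycles in $h$. So the equality holds on $\Gamma$, and by density on $\bG$. Differentiating it gives $\ad\eta=a\ad\xi$.

The second condition in \eqref{X:eq} shows that $u_s=g_s\gamma^{-mp^s}$ lies in $N$. Therefore
\[(a-m)\ad\xi=\lim_{s\to\infty}p^{-s}\log\Ad u_s\in\fn\otimes\Q_p.\]
Theorem~\ref{trans:thm}, applied to $\fw=\{x\in\fg:(a-m)\ad x\in\fn\}$, completes the proof of \eqref{key:eq}.

\emph{Step 4: conclusion.} Since $\fg=\sum\fg_i$, it follows from \eqref{key:eq} that $B_\Q\subset P$ and that the nilradical of $B_\Q$ lies in $J_\Q$. The algebra $B_\Q$ is spanned by its nilradical and the $f_j$, so it remains to see that each $f_j$ is splitting.

If $j\ne i$, then $f_j\ad\fg_i\subset\fn$. So $g\mapsto g_{f_j}$ maps a subgroup of finite index in $N_i$ into $\exp\fn$. The image is finitely generated, hence virtually contained in $\Ad N$. Thus, for $g$ in a subgroup of finite index in $N_i$, we have $g_{f_j}\in\Ad\Gamma$ for all $j\neq i$. Since $\Ad g=\prod_jg_{f_j}$, the same holds for $j=i$. The normal subgroup $\{g\in\Gamma:g_{f_j}\in\Ad\Gamma\}$ therefore meets every $N_i$ in a subgroup of finite index. By Step 2 it has finite index in $\Gamma$.
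\end{proof}

\begin{corollary}\label{Adef:cor}
The ring $A$ and its action on the lattice $AL$ are definable in $G$. If $G^A$ is interpreted in this copy of $A$, then the isoclinism between $G^A$ and $G$ is definable in $G$.
\end{corollary}
\begin{proof}
By Proposition~\ref{BA:prop}, $B_0=A\cap B$ has finite index in $B$. So it is definable and acts definably on $AL$. Choose $\Z$-bases $(\omega_s)$ of $A$ and $(v_t)$ of $AL$. Code $\sum b_s\omega_s\in A$ by the tuple $(b_s)$ from $B_0$. As $A$ is commutative,
\[\Big(\sum b_s\omega_s\Big)\Big(\sum c_tv_t\Big)=\sum b_sc_t(\omega_sv_t)\qquad(b_s,c_t\in B_0).\]
This defines the action, with the $v_t$ and $\omega_sv_t$ as parameters. The action is faithful, so equality of codes and the ring operations are definable too.

The logarithms in \eqref{beta:eq} have bounded denominators, so that map, $\beta$, is definable. An element $x\in\Gamma^A$ corresponds to $g\in\Gamma$ modulo the centers if and only if $\beta[x,h_j]=[g,h_j]$ for $j=1,\dots,r$. Finitely many coset representatives extend this correspondence to $G^A$ and $G$.
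\end{proof}

\section{Proof of Theorem~\ref{nec:thm}}\label{nec:sec}

Let $\bar g$ be a finite generating tuple of $G$. All the parameters used so far are words in $\bar g$. For each $i\le k$ choose a non-zero $v_i\in L\cap e_i\fd$ with $Jv_i=0$. Then $a\mapsto\exp(av_i)$ induces a definable embedding of the additive group of $e_iA/e_iJ$ in $G$.

Given a tuple $\bar x$ in a group $H$, substitute $\bar x$ for $\bar g$ in all these definitions. Let $\phi(\bar x)$ say the following about the resulting objects. If $G$ is virtually abelian, (2)--(4) are replaced by the statement that $H_0$ is abelian.
\begin{enumerate}
\item[(1)] The tuple $\bar x$ satisfies the defining relations of $G$, and so gives $\iota:G\to H$. The formula for $\Gamma$ defines a subgroup $H_0$ that makes $H$ a $G$-pair. The commutator width of $H_0$ is at most that of $\Gamma$.
\item[(2)] The formulas for $A$ and for a $\Z$-basis of $A$ define a commutative $A$-algebra $S$, and $J\otimes_AS\to S$ is injective.
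\item[(3)] Each $R_i=e_iS/e_iJS$ is a domain in which $2\ne0$ and $|R_i/2R_i|=2$. The formula above embeds its additive group in $H$.
\item[(4)] The formulas of Lemma~\ref{interp:lem} interpret in $S$ a $G$-pair with the same bound on commutator width. The formulas of Corollary~\ref{Adef:cor} define an isoclinism between it and $H$.
\item[(5)] The module $M_H$ satisfies the sentence $\tau$ chosen below.
\end{enumerate}
When $H=G$ and $\bar x$ satisfies (1), the module $M_H$ depends only on $H_0$ and on the isomorphism $F\to G/H_0$. There are finitely many possibilities for these. Let $\tau$ be a sentence true in $M_G$ and false in those of the finitely many modules that are not elementarily equivalent to $M_G$.

Clearly $G\models\phi(\bar g)$. Let $\bar x$ be any tuple of $G$ that satisfies $\phi$. By (5), the module it defines is elementarily equivalent to $M_G$. By (3), the additive group of $R_i$ embeds in $G$, so it is finitely generated. The other conditions in (3) force $R_i$ to have characteristic zero and rank one. So $R_i\cong\Z$. Hence $G$ satisfies the following first-order statements:
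\begin{equation}\label{axioms:eq}
\exists\bar x\,\phi(\bar x),\qquad\forall\bar x\,(\phi(\bar x)\to R_i\models\sigma),\qquad\forall\bar x\,(\phi(\bar x)\to M_H\models\theta),
\end{equation}
for all $\sigma\in Th(\Z)$ and $\theta\in Th(M_G)$.

Now let $H$ be any group satisfying \eqref{axioms:eq}, for instance any $H\equiv G$, and choose $\bar x$ satisfying $\phi$. Then $R_i\equiv\Z$, so $S$ is arithmetical by (2) and \eqref{flat:eq}. The $G$-pair in (4) is therefore $G^S$, which gives (D1). Condition (D2) follows from $M_H\equiv M_G$.

To obtain (D3), we add one last clause to $\phi$:
\begin{enumerate}
\item[(6)] $M_H=\iota(M_G)+nM_H$.
\end{enumerate}
This is first-order because $M_G/nM_G$ is finite. It holds for $\bar g$, so $G$ still satisfies \eqref{axioms:eq}. With this final $\phi$, every model of \eqref{axioms:eq} is an abelian deformation of $G$ over an arithmetical algebra. \qed

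\section{Are all abelian deformations elementarily equivalent to $G$?}\label{suff:sec}

We show that they are, by proving that a deformation and $G$ have isomorphic elementary extensions. The first lemma explains the choice of $n$.

\begin{lemma}\label{n:lem}
\textup{(a)} Multiplication by $n$ on $M_G$ factors through a free $\Z F$-module.

\textup{(b)} There is a 1-cocycle $c:G\to M_G$ whose restriction to $Z_G$ is $n$ times the projection.
\end{lemma}
\begin{proof}
(a) Multiplication by $t_1$ factors through the torsion-free quotient $\bar M$ of $M_G$. Multiplication by $|F|$ on $\bar M$ factors through the free module $\Z F\otimes_\Z\bar M$, by $x\mapsto\sum_{\sigma\in F}\sigma\otimes\sigma^{-1}x$.

(b) The module $M_G$ embeds in $\Gamma/\Gamma'$ with quotient $\Gamma/Z_G\Gamma'$, and $t_2$ annihilates $\Ext^1_\Z(\Gamma/Z_G\Gamma',M_G)$. So multiplication by $t_1t_2$ on $M_G$ extends to a homomorphism of groups $f:\Gamma\to M_G$. Let $c$ represent the corestriction of $f$ to $H^1(G,M_G)$. On $\Gamma$ it equals $\sum_{\sigma\in F}\sigma f\sigma^{-1}$, which on $Z_G$ is $n$ times the projection.
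\end{proof}

We use special structures \cite[Section 10.4]{Ho}. Let $\kappa$ be a sufficiently large strong limit cardinal of uncountable cofinality, and let \emph{special} mean special of cardinality $\kappa$, or finite. Every structure under consideration has a special elementary extension. Special structures are $\aleph_1$-saturated, their infinite definable sets have cardinality $\kappa$, and structures interpreted in them are special. Elementarily equivalent special structures are isomorphic.

Put $\hat M=\prod_pM_G\otimes\Z_p$, and let $D$ be the direct sum of $\kappa$ copies of $(M_G)_\Q$.

\begin{lemma}\label{special:lem}
A special $\Z F$-module $M$ with the properties listed in \textup{(D2)} is isomorphic to $\hat M\oplus D$.
\end{lemma}
\begin{proof}
By saturation, $V=\bigcap_mmM$ is divisible and $M/V=\varprojlim M/mM$. By (D2) and K\"onig's lemma this limit is isomorphic to $\hat M$. A divisible group with finite torsion is torsion-free, so $V$ is a $\Q F$-module and $M\cong\hat M\oplus V$.

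Let $\epsilon$ be a primitive central idempotent of $\Q F$. If $\epsilon(M_G)_\Q=0$, a non-zero multiple of $\epsilon$ annihilates $M_G$, hence $M$, and so $\epsilon V=0$. Otherwise the definable set $|F|\epsilon M$ is infinite and has cardinality $\kappa$. Since $|\hat M|<\kappa$, we get $|\epsilon V|=\kappa$. Thus $V\cong D$.
\end{proof}

\emph{Proof of Theorem~\ref{main:thm}.} One direction is Theorem~\ref{nec:thm}. For the other, let $H$ be an abelian deformation over an arithmetical $S$. By (D1) and Corollary~\ref{core:cor}, $\CC(H)\equiv\CC(G)$, and $H_0$ has finite commutator width. So $\CC(H)$ and $M_H$ are definable in the $G$-pair $H$. Replace $H$ by a special elementary extension. This preserves (D2), (D3) and the equivalence $\CC(H)\equiv\CC(G)$. Let $G^*\succeq G$ be special. The cores of $G^*$ and $H$ are then isomorphic, and we fix an isoclinism. We shall prove that $G^*\cong H$.

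\emph{Step 1: correcting $\iota$.} By Lemma~\ref{special:lem}, identify both $M_{G^*}$ and $M_H$ with $\hat M\oplus D$. Call a homomorphism $M_G\to\hat M\oplus D$ \emph{good} if its first component extends to an automorphism of $\hat M$. The second component always extends to $\hat M$, since $D$ is injective. So any two good maps differ by an automorphism of $\hat M\oplus D$. The inclusion $M_G\to M_{G^*}$ is good, because it is bijective modulo every $m$.

Consider $\iota:M_G\to M_H$. If $p\mid n$, its component in $M_G\otimes\Z_p$ is surjective modulo $p$ by (D3). That component therefore extends to a surjective, hence bijective, endomorphism of $M_G\otimes\Z_p$. On the factors with $p\nmid n$ the integer $n$ is invertible. So there is a homomorphism $\lambda:M_G\to\prod_{p\nmid n}M_G\otimes\Z_p$ such that $\iota+n^2\lambda$ has the canonical maps as its components at these primes. Then $\iota+n^2\lambda$ is good.

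By Lemma~\ref{n:lem}(a), $n\lambda$ lifts to a module homomorphism $\mu:M_G\to Z_H$. Replace $\iota:G\to H$ by its twist by $\mu\circ c$, with $c$ as in Lemma~\ref{n:lem}(b). This does not change the core of $H$ or the action of $F$. The induced map $M_G\to M_H$ becomes $\iota+n^2\lambda$. Hence we may assume that it extends to an isomorphism $\psi:M_{G^*}\to M_H$.

\emph{Step 2: lifting the isoclinism.} The module $W_{G^*}=(\Gamma/\Gamma')^*/(\Gamma/\Gamma')$ is a $\Q F$-module, so it is flat. The module $Z_H$ is $\aleph_1$-saturated. By \eqref{ext:eq}, the sequence \eqref{diff:eq} for $U=G^*$ splits. Lemma~\ref{diff:lem} gives a homomorphism $\Phi:G^*\to H$ that extends $\iota$ and induces the isoclinism. Let $\bar\Phi:M_{G^*}\to M_H$ be the induced map.

The difference $\psi-\bar\Phi$ vanishes on $M_G$, so it is defined on the $\Q F$-module $V=M_{G^*}/M_G$. By \eqref{ext:eq}, $\Ext^1_{\Z F}(V,I_H)=0$, so it lifts to a map $V\to Z_H$. Since $G\preceq G^*$, the natural map $V\to W_{G^*}$ is injective, and its image is a direct summand. Extend the lift to $f:W_{G^*}\to Z_H$. The twist of $\Phi$ by $f\circ w$ induces the same isoclinism, and it induces $\psi$ on $M_{G^*}$. By Lemma~\ref{diff:lem} it is an isomorphism. \qed

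\medskip
\emph{Proof of Corollary~\ref{axioms:cor}.} We showed in Section~\ref{nec:sec} that $G$ satisfies \eqref{axioms:eq}, and that every model of \eqref{axioms:eq} is an abelian deformation over an arithmetical algebra. Now apply Theorem~\ref{main:thm}. \qed

\section{The case where no deformations are needed}

\emph{Proof of Theorem~\ref{rigid:thm}.} We know that $G(R)\equiv G$. Conversely, let $H\equiv G$. By Theorem~\ref{nec:thm}, $H$ is an abelian deformation over some $R\equiv\Z$, and $G^R=G(R)$.

The $\Q F$-modules $(\Gamma/\Gamma')_\Q$ and $(Z_G)_\Q$ have no common simple constituent. The module $M_G$ embeds in $\Gamma/\Gamma'$ and is a quotient of $Z_G$, so it is finite, and $n$ annihilates it. By (D2) and (D3), $\iota:M_G\to M_H$ is bijective. Also $M_{G(R)}=M_G$.

Choose a central element $\epsilon\in\Z F$ that annihilates $Z_G$ and acts on $\Gamma/\Gamma'$ as a non-zero integer. It acts invertibly on $W_{G(R)}$. It annihilates $I_H\cong I_{G(R)}$, and hence $Z_H=\iota(Z_G)I_H$. So in the sequence \eqref{diff:eq} for $U=G(R)$, the submodule $\epsilon W_X$ is a complement to $Z_H$. Lemma~\ref{diff:lem} gives $G(R)\cong H$. \qed

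\section{Models which are not isoclinic to any $G(R)$}

\begin{lemma}\label{nonsplit:lem}
There is a countable ring $S\equiv\Z[\varepsilon]$ that is not isomorphic to $R'[\varepsilon]$ for any domain $R'$.
\end{lemma}
\begin{proof}
Fix a prime $p$. Every $R\equiv\Z$ has a canonical homomorphism to $\Z_p$. It extends to $\rho:R[1/p]\to\Q_p$ and identifies $R[1/p]/R$ with $\Q_p/\Z_p$. By compactness we can take $R$ countable, with an element $t$ such that $\rho(t)$ is transcendental. Choose a derivation $\delta$ of the field $\Q_p$ such that $\delta\rho(t)$ lies outside the countable set $\rho(R[1/p])$. Put
\[S=\{r+\varepsilon x: r\in R,\ x\in R[1/p],\ \rho(x)\equiv\delta\rho(r)\bmod\Z_p\}.\]
This is a subring of $R[1/p][\varepsilon]$ containing $\Z[\varepsilon]$. The annihilator of $\varepsilon$ in $S$ is $\varepsilon R=\varepsilon S$, and $S/\varepsilon S=R$. By \eqref{flat:eq}, $S$ is flat over $\Z[\varepsilon]$. The proof of Theorem~\ref{ring:thm} uses only that $A=\Z^k\oplus J$ with $J$ a nilpotent ideal, free of finite rank over $\Z$. So it applies here and gives $S\equiv\Z[\varepsilon]$.

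If $S\cong R'[\varepsilon]$ with $R'$ a domain, the map from $S$ onto its reduced quotient $R$ has a ring section $r\mapsto r+\varepsilon\sigma(r)$. Then $\rho\sigma-\delta\rho$ is an additive map $R/\Z\to\Z_p$. It is zero, because $R/\Z$ is divisible. So $\delta\rho(t)=\rho\sigma(t)$, contrary to the choice of $\delta$.
\end{proof}

\emph{Proof of Theorem~\ref{example:thm}.} Let $H=UT_3(S)$, with $S$ as in Lemma~\ref{nonsplit:lem}. Then $H\equiv G$, while $G(R)=UT_3(R[\varepsilon])$.

For a commutative ring $T$, the commutator map of $UT_3(T)$ is the determinant $T^2\times T^2\to T$. Suppose that $a$ is an additive endomorphism of $T$, and that for every $x\in T^2$ there is $x'$ with $a\det(x,y)=\det(x',y)$ for all $y$. Taking $x=(1,0)$ shows that $a$ is multiplication by an element of $T$. Conversely, every multiplication has this property. So the isoclinism class of $UT_3(T)$ determines the ring $T$. An isoclinism between $H$ and $G(R)$ would therefore give $S\cong R[\varepsilon]$, which is impossible. \qed

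\begin{thebibliography}{99}

\bibitem{AKNS} M. Aschenbrenner, A. Kh\'elif, E. Naziazeno, T. Scanlon, The logical complexity of finitely generated commutative rings, arXiv:1610.04768.

\bibitem{Be} O. V. Belegradek, Model theory of unitriangular groups, Amer. Math. Soc. Transl. Ser. 2, 195 (1999).

\bibitem{FP} C. Fuchs, D. H. Pham, The $p$-adic analytic subgroup theorem revisited, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015); arXiv:1502.00768.

\bibitem{GR} O. Gabber, L. Ramero, \emph{Almost Ring Theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{Ha} P. Hall, The classification of prime-power groups, J. Reine Angew. Math. 182 (1940).

\bibitem{Ho} W. Hodges, \emph{Model Theory}, Cambridge University Press, 1993.

\bibitem{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem{Kh} A. Khelif, Bi-interpr\'etabilit\'e et structures QFA: \'etude de groupes r\'esolubles et des anneaux commutatifs, C. R. Math. Acad. Sci. Paris 345 (2007).

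\bibitem{La} C. Lasserre, Polycyclic-by-finite groups and first-order sentences, J. Algebra 396 (2013).

\bibitem{LO} C. Lasserre, F. Oger, Direct products and elementary equivalence of polycyclic-by-finite groups, arXiv:1309.2490.

\bibitem{Mat} T. Matev, The $p$-adic analytic subgroup theorem and applications, arXiv:1010.3156.

\bibitem{Ma} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem{MS16} A. Miasnikov, M. Sohrabi, On groups elementarily equivalent to a group of triangular matrices $T_n(R)$, arXiv preprint, 2016.

\bibitem{My} A. G. Myasnikov, Definable invariants of bilinear mappings, Siberian Math. J. 31 (1990).

\bibitem{MS11} A. G. Myasnikov, M. Sohrabi, Groups elementarily equivalent to a free nilpotent group of finite rank, Ann. Pure Appl. Logic 162 (2011).

\bibitem{MS13} A. G. Myasnikov, M. Sohrabi, Elementary coordinatization of finitely generated nilpotent groups, arXiv:1311.1391.

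\bibitem{Og} F. Oger, Cancellation and elementary equivalence of finitely generated finite-by-nilpotent groups, J. London Math. Soc. (2) 44 (1991).

\bibitem{Pr} M. Prest, \emph{Model Theory and Modules}, Cambridge University Press, 1988.

\bibitem{Rob} J. Robinson, The undecidability of algebraic rings and fields, Proc. Amer. Math. Soc. 10 (1959).

\bibitem{Rsk} N. S. Romanovskii, On the elementary theory of an almost polycyclic group, Math. USSR Sb. 39 (1981).

\bibitem{Se} D. Segal, \emph{Polycyclic Groups}, Cambridge University Press, 1983.

\bibitem{Words} D. Segal, \emph{Words: Notes on Verbal Width in Groups}, Cambridge University Press, 2009.

\bibitem{So} M. Sohrabi, Arbitrary models of the complete first-order theories of FDZ-rings, arXiv:2603.27730.

\bibitem{MS20} M. Sohrabi, A. G. Myasnikov, Bi-interpretability with $\Z$ and models of the complete elementary theories of $SL_n(\mathcal O)$, $T_n(\mathcal O)$ and $GL_n(\mathcal O)$, $n\ge3$, arXiv:2004.03585.

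\bibitem{Sz} W. Szmielew, Elementary properties of Abelian groups, Fund. Math. 41 (1955).

\end{thebibliography}
\end{document}
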